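\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\calT}{\mathcal T}
\newcommand{\calL}{\mathcal L}
\newcommand{\calE}{\mathcal E}
\newcommand{\AVI}{\textnormal{\textsc{Affine-VI}}}
\DeclareMathOperator{\Gap}{Gap}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{Affine Variational Inequalities Are Hard\\ on Every Convex Body Far from an Ellipsoid}
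\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Anagnostides, Panageas, and Yan recently showed that affine variational inequalities (VIs) are solvable in polynomial time over the Euclidean ball, but are $\PPAD$-hard over the other $\ell_p$ balls. We prove that the hardness is a general fact about convex bodies, governed by the Banach--Mazur distance $D$ to the Euclidean ball.

First, affine VIs are $\PPAD$-hard, under non-uniform reductions and at inverse-polynomial accuracy, over \emph{every} well-bounded family of convex bodies in $\R^d$ with $D\ge d^{\Omega(1)}$. No symmetry, smoothness, or explicit description is assumed. Second, whenever $D$ is superpolylogarithmic in $d$, the body simulates sparse affine VIs over a cube of dimension $D^{1-o(1)}$ at constant average accuracy. Under the non-uniform exponential-time hypothesis for $\PPAD$ and quasilinear PCP for $\PPAD$, every such body therefore requires time $2^{D^{1-o(1)}}$. Third, the exponent is optimal: we give a Las Vegas algorithm for bodies with $k$ convex quadratic constraints that is polynomial for each fixed $k$, and runs in time $2^{D^{1+o(1)}}$ on suitable bodies at distance $D$.

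The reduction locates nonlinearity in the projection onto an arbitrary convex body through a Lindeberg argument, and converts it into independent gates by random sampling.
\end{abstract}

\tableofcontents

\section{Introduction}

Many problems in equilibrium computation and constrained optimization are instances of \emph{variational inequalities (VIs)}~\cite{FP03}. Given a convex body $K\subset\R^d$ and a continuous operator $F:K\to\R^d$, the goal is to find $x\in K$ such that
\begin{equation}\tag{VI}
 \ip{x'-x}{F(x)}\le0\quad\text{for all }x'\in K.
\end{equation}
The simplest operators are affine, $F(x)=Ax+b$. In that case all nonlinearity, and hence all computational difficulty, comes from the shape of $K$.

The shape does matter. Affine VIs over the simplex and the cube encode bimatrix and polymatrix games, and are $\PPAD$-hard~\cite{CDT09,Rub18}. Anagnostides, Panageas, and Yan~\cite{APY26} asked how complexity depends on the geometry of the feasible set, and settled the case of $\ell_p$ balls: affine VIs are tractable for $p=2$ and $\PPAD$-complete for every other fixed rational $p\ge1$. Their reduction uses the formula for the normal of an $\ell_p$ ball, which acts on each coordinate separately. A general convex body has neither such a formula nor preferred coordinates. This leaves the following question.

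\begin{center}
\emph{Can affine VIs be tractable over a convex body that does not resemble an ellipsoid?}
\end{center}

We answer it in the negative, and determine how much hardness a given distance from the ellipsoids forces.

\subsection{Our results}

The \emph{Banach--Mazur distance} from $K$ to the Euclidean ball is
\[
 D(K)=\min\{\lambda\ge1: E\subseteq K\subseteq z+\lambda E\text{ for some ellipsoid $E$ and some }z\in\R^d\}.
\]
It is an affine invariant, and $1\le D(K)\le d$ by John's theorem. We call $K$ \emph{$r$-bounded} if it contains a ball of radius $1/r$ and lies within distance $r$ of the origin. A family $K_d\subset\R^d$ is \emph{well-bounded} if $K_d$ is $\poly(d)$-bounded. Every family becomes well-bounded after an affine change of coordinates. Each such family defines a search problem.

\medskip\noindent\AVI{} over $(K_d)$
\begin{itemize}
\item \emph{Input:} An operator $F(x)=Ax+b$ on $\R^d$ with rational coefficients, and a rational $\epsilon\in(0,1)$.
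\item \emph{Output:} A point $x\in K_d$ with $\Gap_{K_d}(x;F):=\max_{x'\in K_d}\ip{x'-x}{F(x)}\le\epsilon$.
\end{itemize}

Our first result is that distance from the ellipsoids, by itself, implies hardness.

\begin{theorem}[Abridged version of Corollary~\ref{cor:hard}(i)]\label{thm:intro-hard}
Let $(K_d)$ be any well-bounded family with $D(K_d)\ge d^{\Omega(1)}$. Then \AVI{} over $(K_d)$ is $\PPAD$-hard under non-uniform polynomial-time reductions, even for $1$-Lipschitz operators and $\epsilon=1/\poly(d)$.
\end{theorem}

The bodies are arbitrary and need not even be computable, so the reduction receives polynomially many bits of advice about $K_d$. The advice does not depend on the instance being reduced.

Since $D(B_p^d)=d^{|1/2-1/p|}$, the theorem covers the $\ell_p$ balls. It also covers, in any well-bounded position, all polytopes with at most $2^{d^{1-\Omega(1)}}$ facets or vertices, and all $0/1$-polytopes (Appendix~\ref{app:polytopes}).

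Theorem~\ref{thm:intro-hard} follows from a quantitative statement about a single body.

\begin{theorem}[Abridged version of Theorem~\ref{thm:main} and Corollary~\ref{cor:hard}(iii)]\label{thm:intro-sim}
Suppose that $D=D(K)=(\log d)^{\omega(1)}$. Then sparse affine VIs over a cube of dimension $D^{1-o(1)}$, with any constant gap per coordinate, reduce to affine VIs over $K$. Consequently, under the non-uniform exponential-time hypothesis for $\PPAD$ and quasilinear PCP for $\PPAD$, affine VIs over $K$ require time $2^{D^{1-o(1)}}$.
\end{theorem}

The reduction is unconditional. To show that its exponent is optimal, we extend the tractability of the Euclidean ball to several quadratic constraints.

\begin{theorem}[Abridged version of Theorem~\ref{thm:alg}]\label{thm:intro-alg}
Affine VIs over a body defined by $k$ convex quadratic constraints can be solved by a Las Vegas algorithm in expected time $(dk)^{O(k)}\poly(L)$, where the input length $L$ includes $\log(1/\epsilon)$.
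\end{theorem}

The product of a $k$-simplex and a Euclidean ball has $k+2$ constraints, and its distance lies between $k$ and $k+1$. Thus, in the setting of Theorem~\ref{thm:intro-sim}, the easiest bodies at distance $D$ have complexity exactly $2^{D^{1\pm o(1)}}$. We also obtain a computational characterization of Euclidean geometry.

\begin{corollary}[Abridged version of Corollary~\ref{cor:class}]
Assume that $\PPAD$ requires circuits of size $2^{n^{\Omega(1)}}$. A family of convex bodies is within polylogarithmic distortion of a family on which affine VIs are tractable if and only if it is within polylogarithmic distortion of the Euclidean ball.
\end{corollary}

Table~\ref{tab} summarizes the picture.

\begin{table}[ht]
\centering\small
\caption{Complexity of affine VIs. $\dagger$: non-uniform reductions. $\ddagger$: under hypothesis (H2) of Section~\ref{sec:cube}. The last two rows take $D=(\log d)^{\omega(1)}$ and inputs of length $\poly(d)$.}\label{tab}
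\medskip
\begin{tabular}{lll}
\toprule
\textbf{Domain}&\textbf{Complexity}&\textbf{Source}\\
\midrule
Euclidean ball&Polynomial time&\cite{APY26}\\
$\ell_p$ ball, $p\ne2$&$\PPAD$-complete&\cite{APY26}\\
\midrule
$O(1)$ quadratic constraints&Expected polynomial time&Theorem~\ref{thm:intro-alg}\\
Every body with $D\ge d^{\Omega(1)}$&$\PPAD$-hard$^\dagger$&Theorem~\ref{thm:intro-hard}\\
Every body at distance $D$&At least $2^{D^{1-o(1)}}$ $^\ddagger$&Theorem~\ref{thm:intro-sim}\\
Some body at distance $D\pm1$&At most $2^{D^{1+o(1)}}$&Corollary~\ref{cor:tight}\\
\bottomrule
\end{tabular}
\end{table}

\begin{remark}[Bodies close to the ball]
A classification by $D(K)$ must allow some distortion. The convex hull of $B_2^d$ and $\{1+1/d\}\times[-1/d,1/d]^{d-1}$ has distance $1+O(1/d)$. Yet it has a cube as a facet, and an operator with a large first component confines its solutions to that facet.
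\end{remark}

\subsection{Technical overview}

Let $\Pi$ be the Euclidean projection onto $K$. An affine VI can impose any equation $x=\Pi(Ax+b)$. We must therefore build many independent nonlinear gates from one evaluation of $\Pi$, knowing only the number $D$.

\paragraph{Nonlinearity from the central limit theorem.}
The contact points of the optimal inner and outer ellipsoids give two centered random vectors with the same covariance. A suitably normalized sum of about $D$ copies of the first lies far outside $K$, whereas the same sum for the second typically lies in $K$. With many more copies, both sums approach the same Gaussian. Hence, for one of the two vectors, the expected squared distance to $K$ changes with the number of summands.

The rate of this change is the error of the trapezoid rule for a scalar function: the mean response of $\Pi$ to a change in one summand. That response is therefore not affine. This yields $\Omega(D)$ directions in which $\Pi$ is nonlinear on average (Section~\ref{sec:geometry}).

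\paragraph{Decoupling by random sampling.}
These directions may interact, and their average behavior says nothing directly about the particular point that solves a VI. We assign a small random fraction of the directions to gates and leave the rest at random values. The map $\Pi$ sees the resulting values but not the assignment. Conditioned on those values, the output of each gate is a sampling estimate of an average over \emph{all} directions, and this average barely depends on the gate inputs. A union bound then covers all inputs at once (Section~\ref{sec:sampling}).

\paragraph{Excluding large solutions.}
The gates work only on a bounded range. Amplifying their weak nonlinearity could create solutions far outside that range. We show that, apart from a small or bounded error, the vector of gate outputs is always much sparser than the vector of gate inputs. At a fixed point this can be iterated until no large coordinate remains. This step keeps the loss in the reduction subpolynomial (Section~\ref{sec:final}).

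\subsection{Further related work}

\paragraph{VIs and geometry.}
The closest work is~\cite{APY26}. From it we take the plan of extracting a scalar nonlinearity from the boundary of $K$ and shaping it by finite differences. Its reduction is uniform and deterministic, which ours is not. Anagnostides et al.~\cite{ACPSY26} proved hardness over general well-bounded domains, for operators that need not be affine and at exponentially small accuracy. There the operator encodes the hard instance.

\paragraph{Banach space theory.}
Comparing random sums to detect non-Euclidean geometry is the idea behind Kwapie\'n's theorem on type and cotype~\cite{Kwa72}. Pisier~\cite{Pis83} showed that normed spaces with large stable type constants contain almost isometric copies of $\ell_p^k$. Together with~\cite{APY26}, these results suggest another route to Theorem~\ref{thm:intro-hard} for centrally symmetric bodies. We work with the projection instead, which handles asymmetric bodies and gives the optimal exponent. Bhattiprolu, Lee, and Naor~\cite{BLN21} related the approximability of quadratic maximization over symmetric bodies to the type-$2$ constant. The contact-point decomposition we use goes back to Ader and was developed by Grundbacher and Kobos~\cite{GK24,GK26}.

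\paragraph{Approximation by networks.}
Our sampled gates resemble random features~\cite{RR07}. Obtaining monomials from finite differences of a smoothed activation function is a classical device~\cite{LLPS93}.

\paragraph{Few quadratic constraints.}
Quadratic optimization with a fixed number of quadratic constraints, one of them ellipsoidal, is solvable to high accuracy in polynomial time~\cite{Bar93,Bie16}. This corresponds to a symmetric matrix $A$. Theorem~\ref{thm:intro-alg} allows arbitrary $A$.

\section{Preliminaries}

\paragraph{Notation.}
We write $\norm{\cdot}$ for the Euclidean norm and the associated operator norm, and $B_p^d$ for the unit $\ell_p$ ball. Logarithms are in base two, and implicit constants in Sections~\ref{sec:geometry}--\ref{sec:final} are absolute. The support function of $K$ is $h_K(u)=\max_{x\in K}\ip ux$. The function $\clip(s)=\max\{-1,\min\{1,s\}\}$ acts on vectors coordinatewise. For real $k\ge0$, let $\sigma_k(t)$ be the Euclidean distance from $t$ to the set of vectors with at most $k$ nonzero entries. In particular, $\sigma_k(t)=\norm t$ when $k<1$.

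\subsection{Variational inequalities and projections}

The projection $\Pi$ onto $K$ is $1$-Lipschitz. The function $\Psi(y)=\frac12\dist(y,K)^2$ is convex, and its gradient $y-\Pi(y)$ is also $1$-Lipschitz. For $x\in K$ and $x'=\Pi(x+F(x))$, the inequality $\ip{x+F(x)-x'}{x-x'}\le0$ gives
\begin{equation}\label{eq:residual}
 \norm{x-x'}^2\le\ip{x'-x}{F(x)}\le\Gap_K(x;F).
\end{equation}
We also use three standard facts: $D(\cdot)$ does not increase under surjective linear maps, a $k$-cube has distance $\sqrt k$, and a $k$-simplex has distance $k$.

\subsection{Sparse VIs over the cube}\label{sec:cube}

A \emph{sparse instance} of dimension $n$ is a pair $(M,c)$, where $c\in[-1,1]^n$ and $M\in[-1,1]^{n\times n}$ has at most three nonzero entries in each row and column. A \emph{$\delta$-solution} is a point of $[-1,1]^n$ whose gap for the operator $x\mapsto Mx+c$ is at most $\delta n$.

In a two-action polymatrix game of degree three, the sum of the players' regrets is, up to a constant factor, the gap of a sparse instance. The constant inapproximability of such games therefore gives the following.

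\begin{theorem}[\cite{Rub18,DFHM24}]\label{thm:cube}
For some constant $c_0\in(0,1/2]$, finding a $(c_0/n)$-solution of a sparse instance is $\PPAD$-hard.
\end{theorem}

For running-time lower bounds we use two hypotheses, each required for all large $n$.
\begin{enumerate}[label=(H\arabic*)]
\item For some $c>0$, \textsc{End-of-Line} instances of length $n$ require circuits of size $2^{n^c}$.
\item For some $\delta_0\in(0,1/2]$, finding $\delta_0$-solutions of sparse instances of dimension $n$ requires circuits of size $2^{n^{1-o(1)}}$.
\end{enumerate}
Hypothesis (H2) is the circuit version of a standard consequence of the exponential-time hypothesis for $\PPAD$ and quasilinear PCP for $\PPAD$~\cite{BPR16}; see~\cite[Conjecture~2.1 and Lemma~2.2]{Gol26}. A proof of the PCP statement has been announced~\cite{OAI26}.

\section{Geometry of a body far from an ellipsoid}\label{sec:geometry}

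In this section we show that the projection onto $K$ is nonlinear in $\Omega(D)$ directions. We assume that $D=D(K)$, and hence $d\ge D$, exceeds a large absolute constant.

\subsection{Contact points}

We start from an Ader-type decomposition~\cite{GK24,GK26}. Appendix~\ref{app:contact} proves the form we need.

\begin{lemma}\label{lem:contact}
After an invertible affine change of coordinates, $K\subseteq DB_2^d$, and there are finitely supported random unit vectors $u,v$ such that
\[
 \E u=\E v=0,\qquad \E uu^\top=\E vv^\top=:\Sigma,\qquad Dv\in K,\qquad \E h_K(u)=1.
\]
\end{lemma}

We work in these coordinates until the end of Section~\ref{sec:final}. Note that $\tr\Sigma=1$, and that $0=\E[Dv]\in K$, so $h_K\ge0$. We next show that almost all of the trace of $\Sigma$ comes from small eigenvalues.

\begin{lemma}\label{lem:flat}
Let $P$ be the orthogonal projection onto the span of the eigenvectors of $\Sigma$ with eigenvalue greater than $200/D$. Then $\tr(P\Sigma)\le1/100$.
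\end{lemma}

\begin{proof}
Take $u,v$ independent, and write them in an eigenbasis of $\Sigma$ with eigenvalues $\lambda_j$. The slack $s=h_K(u)-D\ip uv$ is nonnegative, and
\[
 \E_v s=h_K(u),\qquad \E_u s=1,\qquad \E_v[sv_j]=-D\lambda_ju_j.
\]
Let $Y$ be the indicator of $h_K(u)\le200$, and put $\alpha_j=\E[Yu_j^2]$. By Cauchy--Schwarz,
\[
 (D\lambda_j\alpha_j)^2=\bigl(\E[sYu_jv_j]\bigr)^2\le\E[sYu_j^2]\,\E[sv_j^2]\le200\,\alpha_j\lambda_j.
\]
For $\lambda_j>200/D$, this gives $\alpha_j\le200/(D^2\lambda_j)\le\lambda_j/200$. Markov's inequality gives $\Pr[Y=0]\le1/200$. Hence $\tr(P\Sigma)=\E\norm{Pu}^2\le1/200+1/200$.
\end{proof}

\subsection{A nonlinear profile}

Set
\[
 N=\lfloor D/10^4\rfloor,\qquad \eta=(\log d)^{-3},\qquad R=40/\eta,
\]
and let $\rho$ be the probability density on $[0,R]$ proportional to $(1+s)^{-5}$. The variables $\xi_0,\xi_1,\xi_2,\dots$ will always be independent samples from $\rho$. Direct integration gives $\rho\le5$ and
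\begin{equation}\label{eq:moments}
 \E\xi_0\le\tfrac13,\qquad 0.3\le\E\xi_0^2\le\tfrac13,\qquad \E\xi_0^3\le1.
\end{equation}
The \emph{profile} of a continuous map $f:\R^N\to\R^N$ is
\[
 \varphi_f(s)=\frac1N\sum_{i=1}^N\E f_i(\xi_1,\dots,\xi_{i-1},s,\xi_{i+1},\dots,\xi_N).
\]
We measure the nonlinearity of a scalar function by the mean error of the trapezoid rule,
\[
 \calT(\varphi)=\E\left[\int_0^{\xi_0}\varphi(s)\,ds-\xi_0\,\frac{\varphi(0)+\varphi(\xi_0)}2\right].
\]
This linear functional vanishes on affine functions. If $\varphi$ is $1$-Lipschitz, the expression in brackets is at most $\xi_0^2$ in absolute value.

\begin{lemma}\label{lem:profile}
There are $a\in[1/d,d]$, $z\in\R^d$ with $\norm z\le d^2$, and $W\in\R^{d\times N}$ with $\norm W^2\le\log d$, such that
\begin{equation}\label{eq:f}
 f(y)=\frac{W^\top\bigl(\Pi(z+aWy)-\Pi(z)\bigr)}{a\log d}
\end{equation}
satisfies $|\calT(\varphi_f)|\ge\eta$. The map $f$ is $1$-Lipschitz, with $f(0)=0$ and $\norm{f(y)}\le2d^2$ for all $y$.
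\end{lemma}

\begin{proof}
For a centered random vector $w$ with independent copies $w_i$, independent of the $\xi_i$, write
\[
 S_k=\sum_{i=1}^k\xi_iw_i,\qquad a_k=\sqrt{D/k},\qquad X_k^w=a_kS_k.
\]
Let $u'=(I-P)u$ and $v'=(I-P)v$. These vectors are centered and have norm at most one. They have the same covariance matrix, whose norm is at most $200/D$.

\emph{Short sums are distinguishable.} We have $\dist(X,K)^2\ge\norm X^2-2h_K(X)$. Since $h_K$ is sublinear and $\xi_i\ge0$,
\[
 \E\dist(X_N^u,K)^2\ge0.3D-\tfrac23\sqrt{DN}\ge0.29D.
\]
On the other hand, $X_N^v=\sum_i(\xi_i/\sqrt{DN})\,Dv_i$ lies in $K$ whenever $\sum_i\xi_i\le\sqrt{DN}$. Otherwise its distance to $K$ is at most its norm. Thus
\[
 \E\dist(X_N^v,K)^2\le\E\left[\frac DN\sum_i\xi_i^2\cdot\frac{\sum_i\xi_i}{\sqrt{DN}}\right]\le\sqrt{DN}\le0.01D.
\]
By Lemma~\ref{lem:flat}, replacing $u,v$ by $u',v'$ moves each sum by at most $\sqrt{D/300}$ in $L^2$. The two bounds become $0.23D$ and $0.025D$, so
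\begin{equation}\label{eq:short}
 \E\Psi(X_N^{u'})-\E\Psi(X_N^{v'})\ge0.1D.
\end{equation}

\emph{Long sums are indistinguishable.} We apply Lindeberg's replacement method with $N'=10^6d$ summands. Let $\tau=\sqrt{D/d}/10$ and $\Psi_\tau(y)=\E\Psi(y+\tau Z)$, where $Z$ is a standard Gaussian vector. Since $0\preceq\nabla^2\Psi\preceq I$ almost everywhere, we have $0\le\Psi_\tau-\Psi\le\tau^2d/2$. For a unit vector $e$, Gaussian integration by parts gives
\[
 |\partial_e^3\Psi_\tau(y)|=\tau^{-1}\bigl|\E[\partial_e^2\Psi(y+\tau Z)\ip Ze]\bigr|\le1/\tau.
\]
Replace the summands of $X_{N'}^{u'}$ by those of $X_{N'}^{v'}$ one at a time. Their first two moments agree, so Taylor's theorem yields
\begin{equation}\label{eq:long}
 \bigl|\E\Psi(X_{N'}^{u'})-\E\Psi(X_{N'}^{v'})\bigr|\le\frac{\tau^2d}2+\frac{N'a_{N'}^3}{3\tau}=\frac D{200}+\frac D{300}.
\end{equation}
By \eqref{eq:short} and \eqref{eq:long}, we can fix $w\in\{u',v'\}$ with $|\E\Psi(X_{N'}^w)-\E\Psi(X_N^w)|\ge0.04D$.

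\emph{The rate of change.} Define
\[
 \chi_k(s)=a_k^{-1}\,\E\ip{w_k}{\nabla\Psi(a_kS_{k-1}+a_ksw_k)}.
\]
This function is $1$-Lipschitz, and $\chi_k(0)=0$ because $w_k$ is centered. Integrating along $w_k$ gives
\[
 \E\Psi(a_kS_k)-\E\Psi(a_kS_{k-1})=a_k^2\,\E\int_0^{\xi_0}\chi_k(s)\,ds.
\]
By exchangeability, $\E\ip{S_k}{\nabla\Psi(a_kS_k)}=ka_k\E[\xi_0\chi_k(\xi_0)]$. Also $a_{k+1}-a_k=-a_k/(2k)+O(a_k/k^2)$ and $\E\norm{S_k}^2\le k$. A first-order expansion therefore gives
\[
 \E\Psi(a_{k+1}S_k)-\E\Psi(a_kS_k)=-\tfrac12a_k^2\,\E[\xi_0\chi_k(\xi_0)]+O(a_k^2/k).
\]
Adding the last two displays, we obtain
\[
 \E\Psi(a_{k+1}S_k)-\E\Psi(a_kS_{k-1})=\frac Dk\,\calT(\chi_k)+O(D/k^2).
\]
Sum over $N\le k<N'$. The error terms total $O(D/N)=O(1)$. At both endpoints, $\E\Psi(a_kS_{k-1})$ is within $a_k^2=O(1)$ of $\E\Psi(X_k^w)$. Since $\sum_k1/k=O(\log d)$, some $k\in[N,N')$ has $|\calT(\chi_k)|=\Omega(1/\log d)$.

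\emph{Fixing the directions.} For this $k$, let $a=a_k$, $z=a\sum_{N<i\le k}\xi_iw_i$, and $W=[w_1\,\cdots\,w_N]$. Then $a\in[1/d,d]$ and $\norm z\le\sqrt{Dk}\,R\le d^2$.

Let $\varphi_{z,W}$ be the profile of $y\mapsto W^\top\Pi(z+aWy)/a$. It is $1$-Lipschitz because $\norm{w_i}\le1$. Exchangeability and $\Pi(y)=y-\nabla\Psi(y)$ give
\[
 \E_{z,W}\,\varphi_{z,W}(s)=s\,\E\norm w^2-\chi_k(s).
\]
Hence $|\E\,\calT(\varphi_{z,W})|=\Omega(1/\log d)$, while always $|\calT(\varphi_{z,W})|\le1$.

The matrices $w_iw_i^\top$, $i\le N$, have norm at most one, and so does the sum of their expectations. The matrix Chernoff bound~\cite{Tro12} gives $\Pr[\norm W^2\ge s]\le d(e/s)^s$ for $s\ge e$, which is at most $1/d$ for $s=\log d$. Thus some realization has both $\norm W^2\le\log d$ and $|\calT(\varphi_{z,W})|=\Omega(1/\log d)$. For it, $|\calT(\varphi_f)|=\Omega(1/\log^2d)\ge\eta$. The remaining claims follow from \eqref{eq:f} and $K\subseteq DB_2^d$.
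\end{proof}

\section{Affine VIs over a general convex body}\label{sec:hard}

We now state the main theorem.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $K\subset\R^d$, $d\ge2$, be an $r$-bounded convex body. Let $n,J$ be positive integers and $\delta\in(0,1/2]$, and suppose that
\begin{equation}\label{eq:hyp}
 D(K)\ge n^{1+1/J}\left(\frac{\log d}\delta\right)^{CJ}.
\end{equation}
Then there are affine maps $(M,c)\mapsto(A,b)$ and $X:\R^d\to\R^n$, with rational coefficients of $O(\log(dr))$ bits, such that for every sparse instance $(M,c)$ of dimension $n$:
\begin{enumerate}[label=(\roman*)]
\item $F(x)=Ax+b$ is $1$-Lipschitz and has coefficients in $[-1,1]$;
\item if $x\in K$ and $\Gap_K(x;F)\le(dr)^{-C}$, then $\clip(X(x))$ is a $\delta$-solution of $(M,c)$.
\end{enumerate}
\end{theorem}

Condition \eqref{eq:hyp} implies $D\ge2^C$, so Section~\ref{sec:geometry} applies. Fix $a,z,W,f$ as in Lemma~\ref{lem:profile}, write $\varphi=\varphi_f$, and set
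\[
 h=\eta/6,\qquad Q=\lceil(\log d)^{20}/\delta\rceil.
\]
Since $d$ is large, $R^2\le Q$, $1/h\le Q$, and $\rho\ge1/Q$ on $[0,R]$. A real number is \emph{in range} if it lies in $[-h,R-1]$.

\subsection{The activation function}

Our gates will evaluate a smoothed derivative of $\varphi$. We take a derivative because it is bounded.

\begin{lemma}\label{lem:activation}
There is a smooth function $\omega$, supported on $[h,2h]$, with $\int\omega=0$ and $|\omega|,|\omega'|\le Q$, such that
\[
 \psi(t)=\int\omega(s)\varphi(t+s)\,ds
\]
has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $|\psi|\le1$, and $|\psi^{(k)}|\le Q$ for $k\le4$.
\item There are $s_1,s_3\in[0,R-2]$ with $|\psi'(s_1)|\ge1/Q$ and $|\psi'''(s_3)|\ge1/Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth probability density $\kappa$ supported on $[1,2]$. Let $\varphi_h(t)=\int\kappa(s)\varphi(t+hs)\,ds$ and $\omega(s)=-h^{-2}\kappa'(s/h)$, so that $\psi=\varphi_h'$. Since $\varphi$ is $1$-Lipschitz, we have $|\varphi_h-\varphi|\le2h$, $|\psi|\le1$, and $|\psi^{(k)}|=O(h^{-k})$. This gives (i). The bounds on $\omega$ are immediate.

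Suppose that $|\psi'|\le\eta$ on $[0,R/2]$. On that interval, $|\varphi(s)-\varphi(0)-\psi(0)s|\le\eta s^2/2+4h$. Treating the event $\xi_0>R/2$ separately and using \eqref{eq:moments}, we get
\[
 |\calT(\varphi)|\le\E\bigl[\eta\xi_0^3/2+6h\xi_0\bigr]+\frac2R\,\E\xi_0^3\le\frac\eta2+\frac\eta3+\frac\eta{20}<\eta,
\]
a contradiction. So $|\psi'(s_1)|\ge\eta$ for some $s_1\in[0,R/2]$.

Let $H=8/\eta$, and let $\tau$ be the maximum of $|\psi'''|$ on $[s_1,s_1+2H]\subseteq[0,R-2]$. By Taylor's theorem,
\[
 8\ge|4\psi(s_1+H)-\psi(s_1+2H)-3\psi(s_1)|\ge2H\eta-2H^3\tau.
\]
Hence $\tau\ge4/H^3=\eta^3/128\ge1/Q$.
\end{proof}

\subsection{Many copies of the activation function}\label{sec:sampling}

The next lemma extracts $m$ approximate evaluations of $\psi$ from a single evaluation of $f$. Part (i) controls very large inputs. Part (ii) gives accuracy on moderate ones.

\begin{lemma}\label{lem:sampling}
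Let $0<\gamma\le1/Q$, let $m\ge1$ be an integer with $m^{1+1/J}\gamma^{-31}\le N$, and put $\beta=\gamma m^{-1/J}$. There are an affine map $y:\R^m\to\R^N$ with coefficients in $[0,R]$, and a matrix $\Lambda\in\R^{m\times N}$ with $\norm\Lambda\le1$, such that $g(t)=\Lambda f(y(t))$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $\norm t_\infty\le d^4$, then for every real $k\in[0,m]$,
\[
 \sigma_{\beta k}(g(t))\le2Q\,\sigma_k(t)+\gamma\norm t+5Q\sqrt m.
\]
\item If $\norm t\le\sqrt m/\gamma$, then
\[
 \sum_{j:\ t_j\text{ in range}}|g_j(t)-\psi(t_j)|\le\gamma m.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $B=m^{1/J}\gamma^{-17}$ and $\pi=mB/N\le\gamma^{14}$. Give each $i\in[N]$ a label $\ell_i$, equal to each $j\in[m]$ with probability $B/N$, and equal to $0$ otherwise. Draw $\zeta_i$ uniformly from $[0,1]$ and $\xi_i$ from $\rho$. All choices are independent. Write $\xi=(\xi_1,\dots,\xi_N)$, $\calL_j=\{i:\ell_i=j\}$, and $\calL=\bigcup_{j\ge1}\calL_j$. Define
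\[
 y_i(t)=\begin{cases}t_j+\zeta_i,&\ell_i=j\ge1,\\ \xi_i,&\ell_i=0,\end{cases}
 \qquad
 g_j(t)=\frac1B\sum_{i\in\calL_j}\omega(\zeta_i)f_i(y(t)).
\]
The second formula specifies $\Lambda$. Let $y^\circ(t)$ be $y(t)$ with the offsets $\zeta_i$ omitted. For $S\subseteq[N]$, let $f_S$ denote the coordinates of $f$ in $S$.

Let $\calE$ be the event that $|\calL_j|\le2B$ for all $j\in[m]$ and $\norm{f_\calL(\xi)}^2\le10mBR^2$. The labels are independent of $\xi$, and $\norm{f(\xi)}^2\le NR^2$. The Chernoff and Markov inequalities therefore give $\Pr[\calE]\ge0.8$.

On $\calE$, we have $\norm\Lambda\le Q\sqrt{2/B}\le1$, since the rows of $\Lambda$ have disjoint supports. The map $y$ is $\sqrt{2B}$-Lipschitz, so $g$ is $2Q$-Lipschitz. Moreover, for every $t$ and each $y\in\{y(t),y^\circ(t)\}$,
\begin{equation}\label{eq:energy}
 \norm{y-\xi}\le\sqrt{2B}\,(\norm t+R\sqrt m),\qquad
 \norm{f_\calL(y)}\le\sqrt{2B}\,\norm t+5R\sqrt{mB}.
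\end{equation}
We show that, with probability $0.8-o(1)$, both conclusions hold together with $\calE$.

\medskip\noindent\emph{Proof of (i).}
Condition on labels and $\xi$ satisfying $\calE$, and put $g^\circ(t)=\Lambda f(y^\circ(t))$. For fixed $t$, the vector $f(y^\circ(t))$ is now fixed, while the weights $\omega(\zeta_i)$ are independent and centered. Choose $\lambda>0$ with $2e^{-\lambda^2/2}=d^{-1-7/\beta}$. Then $\lambda^2=O(\log d/\beta)$, so $\lambda/\sqrt B\le\gamma^7$. By Hoeffding's inequality, the events
\[
 |g_j^\circ(t)|>\frac{\lambda Q}B\norm{f_{\calL_j}(y^\circ(t))},\qquad j\in[m],
\]
have probability at most $d^{-1-7/\beta}$ each, and they are independent. For an integer $k\ge1$, more than $\beta k$ of them occur with probability at most $(md^{-1-7/\beta})^{\beta k}\le d^{-7k}$.

There are at most $d^{6k}$ integer vectors $t$ with at most $k$ nonzero entries and $\norm t_\infty\le d^4$. Hence, with probability at least $1-2/d$, all such pairs $(k,t)$ satisfy
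\begin{equation}\label{eq:sparse}
 \sigma_{\beta k}(g^\circ(t))\le\frac{\lambda Q}B\norm{f_\calL(y^\circ(t))}\le\gamma\norm t+\sqrt m,
\end{equation}
by \eqref{eq:energy}. The case $k=0$ follows from $k=1$, because $\beta<1$.

For general $t$ and real $k$, keep the $\lfloor k\rfloor$ entries of $t$ of largest magnitude and round them toward zero to integers. The resulting vector $t'$ has $\norm{t'}\le\norm t$ and $\norm{t-t'}\le\sigma_k(t)+\sqrt m$. Also $\norm{g(t')-g^\circ(t')}\le\norm\Lambda\sqrt{2mB}\le2Q\sqrt m$. Applying \eqref{eq:sparse} to $t'$ and using the Lipschitz bound on $g$ proves (i).

\medskip\noindent\emph{Proof of (ii).}
Round each entry of $t$ toward zero to a multiple of $\gamma^3$. Entries in range stay in range. On $\calE$, their total contribution to the sum in (ii) changes by $O(\gamma^2m)$. It therefore suffices to prove the bound $\gamma m/2+O(\gamma^2m)$ for the rounded vectors, of which there are at most $d^m$. Fix one, and let $I=\{j:t_j\text{ is in range}\}$ and $y=y(t)$.

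\emph{Step 1: truncation.} Let $T=\gamma^{-5}$. Let $\tilde f$ be $f$ with each coordinate truncated to $[-T,T]$, and put $\tilde g=\Lambda\tilde f(y)$. The map $\tilde f$ is $1$-Lipschitz, and $|f_i-\tilde f_i|\le f_i^2/T$. On $\calE$, \eqref{eq:energy} gives
\[
 \norm{g(t)-\tilde g}_1\le\frac Q{BT}\norm{f_\calL(y)}^2=O(\gamma^2m).
\]

\emph{Step 2: conditioning on the input of $f$.} In this step we do not condition on $\calE$. The pairs $(\ell_i,y_i)$ are independent and identically distributed, and $y_i$ has density
\[
 \rho_t(s)=(1-\pi)\rho(s)+\frac BN\sum_{j=1}^m\mathbf 1[t_j\le s\le t_j+1].
\]
Thus $|\rho_t-\rho|\le5\pi$, and $\rho_t\ge1/(2Q)$ on $[0,R]$. Given $y$, the vector $\tilde f(y)$ is fixed and the labels remain independent, with
\[
 \Pr[\ell_i=j\mid y]=\frac{B\,\mathbf 1[t_j\le y_i\le t_j+1]}{N\rho_t(y_i)}.
\]
Since $\zeta_i=y_i-t_j$ on $\calL_j$, it follows that
\[
 \mu_j:=\E[\tilde g_j\mid y]=\frac1N\sum_{i=1}^N\frac{\omega(y_i-t_j)}{\rho_t(y_i)}\,\tilde f_i(y).
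\]
For $j\in I$, only indices with $y_i\in[0,R]$ contribute.

Fix signs $\theta\in\{\pm1\}^I$. Given $y$, the quantity $B\sum_{j\in I}\theta_j\tilde g_j$ is a sum of $N$ independent terms. Each is bounded by $QT$ and is nonzero with probability at most $2Q\pi$. The total variance is thus at most $2Q^3T^2mB$. Bernstein's inequality gives
\[
 \Pr\left[\sum_{j\in I}\theta_j(\tilde g_j-\mu_j)>\frac{\gamma m}2\right]\le\exp\left(-\Omega\Bigl(\frac{\gamma^2mB}{Q^3T^2}\Bigr)\right)\le\exp(-\Omega(Q^2m))\le d^{-3m}.
\]
By a union bound over $\theta$ and $t$, with probability $1-o(1)$ every rounded $t$ satisfies $\sum_{j\in I}|\tilde g_j-\mu_j|\le\gamma m/2$.

\emph{Step 3: removing the other inputs.} Define
\[
 \hat\psi(s)=\frac1N\sum_{i=1}^N\frac{\omega(\xi_i-s)}{\rho(\xi_i)}\,\tilde f_i(\xi),
\]
which does not depend on $t$. We compare $\mu_j$ with $\hat\psi(t_j)$ for $j\in I$, on the event $\calE$. The indices in $\calL$ contribute $O(\pi Q^2T)$ to each. For the other indices, $y_i=\xi_i$. Replacing $\rho_t$ by $\rho$ costs $O(\pi Q^3T)$. Replacing $\tilde f(y)$ by $\tilde f(\xi)$ then costs at most $Q^2\norm{y-\xi}/\sqrt N=O(Q^2\sqrt\pi/\gamma)$, by \eqref{eq:energy}. Hence $|\mu_j-\hat\psi(t_j)|=O(\gamma^2)$.

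\emph{Step 4: identifying the average.} Let $s$ be in range. Without truncation, the expectation of $\hat\psi(s)$ would be $\int\omega(x-s)\varphi(x)\,dx=\psi(s)$. Truncation changes it by at most $Q^2R^2/T\le\gamma^2$.

On $[0,R]$, the weight $x\mapsto\omega(x-s)/\rho(x)$ is bounded by $Q^2$ and is $6Q^2$-Lipschitz. So $\hat\psi(s)$ is a $(7Q^2T/\sqrt N)$-Lipschitz function of $\xi\in[0,R]^N$. Every Lipschitz function $p$ on $[0,R]$ satisfies
\[
 \Var p(\xi_0)\le R\int_0^R(p')^2\le Q^2\,\E\,p'(\xi_0)^2.
\]
Applying this in each coordinate, through the Efron--Stein inequality, gives $\Var\hat\psi(s)\le49Q^6T^2/N\le49\gamma^{15}$.

Both $\hat\psi$ and $\psi$ are $\gamma^{-7}$-Lipschitz in $s$. Apply Chebyshev's inequality with deviation $\gamma^2$ on a net of spacing $\gamma^9$, which has $O(\gamma^{-10})$ points. With probability $1-O(\gamma)$, we get $|\hat\psi(s)-\psi(s)|=O(\gamma^2)$ for every $s$ in range.

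Adding the four estimates proves (ii).
\end{proof}

\subsection{Approximating the clipping function}

We call one approximate evaluation of $\psi$ a \emph{gate}. It has an input $t_j$ and an output $o_j$. We next build the clipping function from gates. The result is read from the last gate alone, with a small coefficient. This will keep it bounded even when earlier gates fail.

\begin{lemma}\label{lem:gadget}
There are numbers $q\le Q^2$, $G_0\le Q^{O(1)}$, and $\alpha$ with $|\alpha|\le Q^4$, and affine functions $t_j=t_j(x,o_1,\dots,o_{j-1})$, $j\in[q]$, with coefficients bounded by $G_0$, such that the following holds. If $|x|\le Q^8$, and $|o_j-\psi(t_j)|\le1/G_0$ whenever $t_j$ is in range, then
\[
 \alpha\,(o_q-\psi(s_1))=\clip(x)+O(1/Q).
\]
\end{lemma}

\begin{proof}
The odd polynomial $p(s)=(3s-s^3)/2$ maps $[-1,1]$ to itself. It satisfies $p(s)\ge11s/8$ on $[0,1/2]$, and $1-p(s)\le\frac34(1-s)$ on $[1/2,1]$. Hence, for some $k=O(\log Q)$, its $k$-fold iterate $p^{\circ k}(s)$ is within $1/Q$ of $\sgn s$ whenever $Q^{-9}/2\le|s|\le1$.

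Let $\theta_l=-1+(2l-1)/Q$ for $l\in[Q]$. The average of $\sgn(x-\theta_l)$ is within $1/Q$ of $\clip(x)$, and at most one $l$ has $|x-\theta_l|<1/Q$. Therefore
\begin{equation}\label{eq:ramp}
 \frac1Q\sum_{l=1}^Qp^{\circ k}\left(\frac{x-\theta_l}{2Q^8}\right)=\clip(x)+O(1/Q).
\end{equation}

We evaluate each of the $Qk$ cubes in \eqref{eq:ramp} with four gates. Put $\tau=5^{-k}Q^{-4}$ and take $G_0\ge\tau^{-4}$. To cube $s\in[-2,2]$, use the inputs $s_3+i\tau s$ for $i=0,1,2,3$, all of which are in range. By Lemma~\ref{lem:activation}, the third finite difference of the outputs, divided by $\tau^3\psi'''(s_3)$, equals
\[
 s^3+O(\tau Q^2+Q\tau^{-3}/G_0)=s^3+O(5^{-k}Q^{-2}).
\]
Since $p$ is $5$-Lipschitz on $[-2,2]$, induction shows that every computed iterate is within $O(Q^{-2})$ of the true one, and in particular stays in $[-2,2]$. The computed iterates are affine in $x$ and the earlier outputs, with coefficients at most $Q^{O(1)}$. We choose $G_0$ large enough to bound all the resulting input coefficients.

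Let $s$ be the computed value of \eqref{eq:ramp}. Give the last gate the input $s_1+Q^{-3}s$, which is in range, and set $\alpha=Q^3/\psi'(s_1)$. Taylor's theorem gives $\alpha(o_q-\psi(s_1))=s+O(1/Q)$. We used $4Qk+1\le Q^2$ gates.
\end{proof}

\subsection{The affine VI construction}

Take $n$ copies of the network of Lemma~\ref{lem:gadget}, with $m=qn$ gates in total. For a vector $o\in\R^m$ of outputs, let
\[
 \hat x_i=\alpha\,(o_{\mathrm{last}(i)}-\psi(s_1)),
\]
where $\mathrm{last}(i)$ is the last gate of copy $i$. Given a sparse instance $(M,c)$, feed copy $i$ the value $\hat x_i+(M\hat x+c)_i$. The vector of gate inputs then has the form $t=\Gamma o+e$, where $\Gamma$ and $e$ depend affinely on $(M,c)$.

Each row and column of $\Gamma$ has at most $5q$ nonzero entries. So there is $G\le Q^{O(1)}$, with $G\ge\max\{G_0,7Q\}$, such that for every sparse instance, $\norm\Gamma\le G$, $\norm e_\infty\le G$, and each column of $\Gamma$ has at most $G$ nonzero entries.

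Set $\gamma=G^{-4J}$. Since $Q\le(\log d/\delta)^{21}$, condition \eqref{eq:hyp} with $C$ large gives
\[
 m^{1+1/J}\gamma^{-31}\le n^{1+1/J}Q^4G^{124J}\le N.
\]
Thus Lemma~\ref{lem:sampling} applies, and $m,1/\gamma\le d$. With $y$ and $\Lambda$ from that lemma, define
\begin{equation}\label{eq:F}
 o(x)=\frac{\Lambda W^\top(x-\Pi(z))}{a\log d},\qquad t(x)=\Gamma o(x)+e,\qquad F(x)=z+aWy(t(x))-x.
\end{equation}
All three maps are affine in $x$. Let $X(x)$ be the vector $\hat x$ computed from $o(x)$.

\subsection{Completing the proof of Theorem~\ref{thm:main}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x\in K$ satisfy $\Gap_K(x;F)\le d^{-4}$, and write $o=o(x)$, $t=t(x)$, and $\hat x=X(x)$. Put $x'=\Pi(x+F(x))$. By \eqref{eq:f} and \eqref{eq:F}, we have $o(x')=g(t)$. Hence \eqref{eq:residual} gives
\begin{equation}\label{eq:consistent}
 \norm{o-g(t)}\le\norm{x-x'}/a\le1/d\le\gamma.
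\end{equation}
Since $\norm{g(t)}\le2d^2$, we also get the crude bound $\norm t\le G(2d^2+1)+G\sqrt m\le d^4$.

\emph{The inputs are moderate.} Multiplication by $\Gamma$ increases the support size of a vector by a factor of at most $G$. By Lemma~\ref{lem:sampling}(i) and \eqref{eq:consistent}, for every $k\in[0,m]$,
\[
 \sigma_{G\beta k}(t)\le G\sigma_{\beta k}(o)+G\sqrt m\le G^2\bigl(\sigma_k(t)+\gamma\norm t+\sqrt m\bigr).
\]
Start at $k=m$, where $\sigma_m(t)=0$, and apply this inequality $J$ times. Since $(G\beta)^Jm=(G\gamma)^J<1$, we obtain
\[
 \norm t\le2G^{2J}\bigl(\gamma\norm t+\sqrt m\bigr).
\]
As $2G^{2J}\gamma\le1/2$, it follows that $\norm t\le4G^{2J}\sqrt m\le\sqrt m/\gamma$.

\emph{Most copies work.} Call gate $j$ \emph{faulty} if $t_j$ is in range and $|o_j-\psi(t_j)|>1/G$. By Lemma~\ref{lem:sampling}(ii) and \eqref{eq:consistent}, at most $2G\gamma m\le n/Q$ gates are faulty.

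Call gate $j$ \emph{large} if $|o_j|>Q^3$. Lemma~\ref{lem:sampling}(i) with $k=m$ now gives $\sigma_{\beta m}(o)\le6Q\sqrt m$. So at most $\beta m+36m/Q^4\le n/Q$ gates are large.

If the last gate of copy $i$ is not large, then $|\hat x_i|\le2Q^7$. Each copy reads at most four last gates, and each last gate is read by at most four copies. Thus all but $5n/Q$ copies contain no faulty gate and receive a value of magnitude at most $8Q^7+1\le Q^8$. For these copies, Lemma~\ref{lem:gadget} gives
\begin{equation}\label{eq:fixed}
 \hat x_i=\clip\bigl(\hat x_i+(M\hat x+c)_i\bigr)+O(1/Q).
\end{equation}

\emph{Decoding.} Put $\bar x=\clip(\hat x)$ and $H=M\bar x+c$. Whenever \eqref{eq:fixed} holds for $i$, we have $\bar x_i=\hat x_i+O(1/Q)$. For all but $20n/Q$ indices $i$, it holds both for $i$ and for every $i'$ with $M_{ii'}\ne0$. For those indices, $|\bar x_i-\clip(\bar x_i+H_i)|=O(1/Q)$.

Since $|H_i|\le4$, coordinate $i$ contributes to the gap on the cube the amount
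\[
 |H_i|(1-\bar x_i\sgn H_i)\le4\min\{|H_i|,\,1-\bar x_i\sgn H_i\}=4\,|\bar x_i-\clip(\bar x_i+H_i)|\le8.
\]
The gap of $\bar x$ is therefore $O(n/Q)\le\delta n/2$.

\emph{Rescaling and rounding.} It remains to undo the change of coordinates $x\mapsto U(x-x_0)$ from Lemma~\ref{lem:contact}. The point $x_0$ lies in the original body, so $\norm{x_0}\le r$. That body contains a ball of radius $1/r$, so $\norm U\le Dr$. On the original body, the operator $x\mapsto U^\top F(U(x-x_0))$ has the same gap as $F$ has at the corresponding point.

In the original coordinates, all coefficients of $X$ and of the map $(M,c)\mapsto(A,b)$ are bounded by $(dr)^{O(1)}$. Divide the operator by a suitable $(dr)^{O(1)}$ to make $\norm A,\norm b\le1/2$. The required gap becomes $(dr)^{-O(1)}$. Now round both maps to $O(\log(dr))$ bits. With a large enough constant, this preserves (i) and changes every gap over $K$ by at most half the required gap. It changes the decoded gap by at most $\delta n/2$, because $\delta\ge1/d$. This proves (ii).
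\end{proof}

\subsection{Complexity consequences}

\begin{corollary}\label{cor:hard}
Let $(K_d)$ be a well-bounded family, and write $D=D(K_d)$. The following hold for \AVI{} over $(K_d)$, with $1$-Lipschitz operators, inputs of length $\poly(d)$, and $\epsilon=1/\poly(d)$.
\begin{enumerate}[label=(\roman*)]
\item If $D\ge d^{\Omega(1)}$, the problem is $\PPAD$-hard under non-uniform polynomial-time reductions.
\item Under (H1), there are constants $c,C'>0$ such that the problem requires circuits of size $2^{D^c}$ in every large dimension $d$ with $D\ge(\log d)^{C'}$.
\item Under (H2), if $D=(\log d)^{\omega(1)}$, the problem requires circuits of size $2^{D^{1-o(1)}}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The two affine maps in Theorem~\ref{thm:main} serve as advice. Given them, the reduction and the decoding take polynomial time.

Take $J=1$ and $\delta=c_0/n$. If $D\ge(\log d)^{2C}$ and $d$ is large, then \eqref{eq:hyp} holds for every $n\le D^{c'}$, where $c'>0$ is an absolute constant. Theorem~\ref{thm:cube} now gives (i). It also gives (ii), since the $\poly(d)$ cost of the reduction is negligible when $C'$ is large.

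For (iii), fix $J\ge2$, and take $\delta=\delta_0$ and $n=\lfloor D^{1-1/J}\rfloor$. Then $n^{1+1/J}\le D^{1-1/J^2}$, so \eqref{eq:hyp} holds for large $d$. This gives the lower bound $2^{D^{1-1/J-o(1)}}$, and $J$ is arbitrary.
\end{proof}

Two bodies $K,K'$ are \emph{within distortion $\lambda$} if $K''\subseteq K\subseteq z+\lambda K''$ for some affine image $K''$ of $K'$ and some $z$. In that case $D(K)\le\lambda D(K')$.

\begin{corollary}\label{cor:class}
Assume (H1). For a family $(K_d)$ of convex bodies, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $D(K_d)\le(\log d)^{O(1)}$.
\item \AVI{} is solvable in polynomial time over some well-bounded family within distortion $(\log d)^{O(1)}$ of $(K_d)$.
\item \AVI{} has circuits of quasi-polynomial size over some such family.
\end{enumerate}
\end{corollary}

\begin{proof}
The polynomial-time algorithm for the Euclidean ball~\cite{APY26} shows that (i) implies (ii). Clearly (ii) implies (iii). If $(K_d')$ is as in (iii), then Corollary~\ref{cor:hard}(ii) forces $D(K_d')\le(\log d)^{O(1)}$, and (i) follows.
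\end{proof}

\section{Affine VIs with few quadratic constraints}

In this section we give the algorithm that matches Corollary~\ref{cor:hard}(iii). Let $d\ge2$ and
\[
 K=\{x\in\R^d:q_i(x)\le0\text{ for all }i\in[k]\},
\]
where the $q_i$ are rational convex polynomials of degree at most two with $q_i(0)<0$. The input also includes a rational $r$ with $K\subseteq rB_2^d$. Let $L$ be the total encoding length of these data, $A$, $b$, and $\epsilon$.

\begin{theorem}\label{thm:alg}
A Las Vegas algorithm computes a rational $x\in K$ with $\Gap_K(x;F)\le\epsilon$, for $F(x)=Ax+b$, in expected time $(dk)^{O(k)}\poly(L)$.
\end{theorem}

\begin{proof}
We perturb $F$ to $F'(x)=A'x+b'$, with $\norm{F'-F}\le\epsilon/(4r)$ on $K$. Any exact solution for $F'$ then has gap at most $\epsilon/2$ for $F$. Choose $A'=A+\tau I$ invertible, by trying $d+1$ small rational values of $\tau$. The vector $b'$ will be random.

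Write $\nabla q_i(x)=H_ix+c_i$ and $M(\lambda)=\sum_i\lambda_iH_i-A'$. By Slater's condition, $x$ is an exact solution for $F'$ if and only if some $\lambda\in\R^k$ satisfies
\begin{equation}\label{eq:kkt}
 M(\lambda)x+\sum_i\lambda_ic_i=b',\qquad\lambda_i\ge0,\quad q_i(x)\le0,\quad\lambda_iq_i(x)=0\quad(i\in[k]).
\end{equation}
A solution exists by Brouwer's theorem. By Carath\'eodory's theorem, we may assume that the gradients $\nabla q_i(x)$ with $\lambda_i>0$ are linearly independent.

\emph{Avoiding singular multipliers.} For $S\subseteq[k]$, let $V_S$ be the set of points where the $q_i$, $i\in S$, vanish and have independent gradients. It has dimension at most $d-|S|$. Since $\det M(0)\ne0$, the set $Y_S=\{\lambda\in\R^S:\det M(\lambda)=0\}$ has dimension less than $|S|$, and is empty if $S=\emptyset$. Let $Z_S$ be the image of $V_S\times Y_S$ under $(x,\lambda)\mapsto M(\lambda)x+\sum_i\lambda_ic_i$. It is semialgebraic of dimension less than $d$.

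Elimination of one block of quantifiers~\cite[Chapter~14]{BPR06} describes $Z_S$ by sign conditions on $2^{\poly(d,k)}$ nonzero polynomials of degree $2^{\poly(d,k)}$. Since $Z_S$ has empty interior, their product vanishes on $Z_S$. Thus $\bigcup_SZ_S$ lies in the zero set of one nonzero polynomial of degree $2^{\poly(d,k)}$.

Draw $b'$ from a grid near $b$ with sufficiently many, but $2^{\poly(d,k)}$, values per coordinate. By the Schwartz--Zippel lemma, $b'\notin\bigcup_SZ_S$ with probability at least $1/2$. In that case \eqref{eq:kkt} has a solution with $\Delta(\lambda):=\det M(\lambda)\ne0$.

\emph{Solving for the multipliers.} Substitute $x(\lambda)=M(\lambda)^{-1}(b'-\sum_i\lambda_ic_i)$. By Cramer's rule, the conditions
\[
 \Delta(\lambda)\ne0,\qquad\lambda_i\ge0,\qquad\Delta(\lambda)^2q_i(x(\lambda))\le0,\qquad\lambda_i\Delta(\lambda)^2q_i(x(\lambda))=0
\]
form a system of $O(k)$ polynomial conditions of degree $O(d)$ in $k$ variables. Its coefficients can be found by interpolation. In time $(dk)^{O(k)}\poly(L)$, one can decide whether such a system is feasible and, if so, compute a real univariate representation of a solution~\cite[Chapter~13]{BPR06}. If it is infeasible, we draw a new $b'$. Otherwise $x(\lambda)$ is an exact solution for $F'$, and root approximation gives $\poly(L)$ bits of it within the same time bound.

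Finally, convexity gives $q_i((1-\theta)x(\lambda))\le\theta q_i(0)<0$ for $\theta\in(0,1)$. The gap and the $q_i$ are $2^{\poly(L)}$-Lipschitz near $K$. So for a suitable $\theta=2^{-\poly(L)}$, a $\poly(L)$-bit approximation of $(1-\theta)x(\lambda)$ is feasible and has gap at most $\epsilon$.
\end{proof}

\begin{corollary}\label{cor:tight}
For every integer-valued $k=k(d)$ with $1\le k<d$, there is a well-bounded family with $k\le D(K_d)\le k+1$ over which \AVI{} is solvable in expected time $2^{O(k\log d)}\poly(L)$.
\end{corollary}

\begin{proof}
Let $K_d$ be the product of the simplex $\{x\in\R^k:x_i\ge-1,\ \sum_ix_i\le1\}$ and $B_2^{d-k}$. It has $k+2$ constraints, so Theorem~\ref{thm:alg} applies. It projects onto a $k$-simplex, so $D(K_d)\ge k$. A regular simplex of inradius one has circumradius $k$, so $D(K_d)\le\sqrt{k^2+1}$.
\end{proof}

\section{Conclusions}

We have shown that the hardness of affine VIs requires no special structure of the feasible set. Distance $D$ from the ellipsoids suffices to simulate a cube of dimension $D^{1-o(1)}$, and under (H2) this exponent is optimal. Up to polylogarithmic distortion, and assuming (H1), the Euclidean ball is the only tractable geometry.

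Two questions remain. The first is to find an invariant that separates easy from hard bodies very close to the ball, where both kinds occur. The second is whether distance from the ellipsoids also forces hardness for more structured operators, such as those arising from quadratic min-max problems.

\appendix

\section{The contact-point decomposition}\label{app:contact}

\begin{proof}[Proof of Lemma~\ref{lem:contact}]
Choose coordinates in which $p+B_2^d\subseteq K\subseteq DB_2^d$ for some $p$. Let $\mathcal I$ be the set of unit vectors $u$ with $h_K(u)=1+\ip up$, and let $\mathcal O$ be the set of unit vectors $v$ with $Dv\in K$. Both are compact, and both are nonempty by the minimality of $D$. It suffices to show that the convex hulls of
\[
 \{(uu^\top,u,0):u\in\mathcal I\}\quad\text{and}\quad\{(vv^\top,0,v):v\in\mathcal O\}
\]
intersect. Indeed, a common point gives centered distributions with equal covariance, and then $\E h_K(u)=1+\ip{\E u}p=1$.

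Suppose that they are disjoint. Strict separation gives a symmetric matrix $S$ and vectors $a,b$ with
\[
 u^\top Su+\ip au>0>v^\top Sv+\ip bv\qquad\text{for all }u\in\mathcal I,\ v\in\mathcal O.
\]
Here we made the threshold zero by subtracting a multiple of $I$ from $S$. Let $U=I+\tau S$ for small $\tau>0$.

At a unit vector $u$, the support function of $U(K-p)+\tau a$ is at least
\[
 \norm{Uu}+\tau\ip au\ge1+\tau(u^\top Su+\ip au).
\]
This is at least one on a fixed neighborhood of $\mathcal I$. Outside that neighborhood, $h_{K-p}$ exceeds one by a positive margin. So $UK$ contains a unit ball for small $\tau$.

For $x\in K/D$, we have
\[
 \norm{Ux+\tau b}^2=\norm x^2+2\tau(x^\top Sx+\ip bx)+O(\tau^2).
\]
For small $\tau$, this is less than one on a fixed neighborhood of $\mathcal O$. Outside that neighborhood, $\norm x$ is bounded away from one. So $UK$ lies in a ball of radius less than $D$, which contradicts the definition of $D$.
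\end{proof}

\section{Polytopes are far from ellipsoids}\label{app:polytopes}

The following estimates, obtained by standard arguments, justify the examples after Theorem~\ref{thm:intro-hard}.

\begin{lemma}
Let $K\subset\R^d$ be a full-dimensional polytope.
\begin{enumerate}[label=(\roman*)]
\item If $K$ has at most $V$ vertices or at most $V$ facets, then $D(K)=\Omega(\sqrt{d/\log V})$.
\item If all vertices of $K$ lie in $\{0,1\}^d$, then $D(K)=\Omega((d/\log d)^{1/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $D=D(K)$ and choose coordinates with $B_2^d\subseteq K\subseteq2DB_2^d$. The scaled polar body $2DK^\circ$ satisfies the same inclusions, and one of these two bodies has at most $V$ vertices. The expectation of its support function at a standard Gaussian vector is $\Omega(\sqrt d)$, and is also $O(D\sqrt{\log V})$. This proves (i).

For (ii), let $V$ be the number of vertices. By the Sauer--Shelah lemma, some coordinate projection of $K$ is a cube of dimension at least $\log V/\log(d+1)$. Hence $D\ge\sqrt{\log V/\log(d+1)}$. Multiplying this bound by the one in (i) proves (ii).
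\end{proof}

\end{document}
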